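# Second adjointness and Deligne–Lusztig duality for real reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the second adjointness conjecture of Chen, Gaitsgory and Yom Din for $(\mathfrak g,K)$-modules over $\mathbb C$, and extend it from minimal parabolics to all real parabolics. We then answer a question of Gaitsgory and Yom Din: the inverse Serre functor on $(\mathfrak g,K)$-modules is the Deligne–Lusztig complex of induction and Jacquet functors. We also give a closed formula for the Serre functor, valid for every reductive spherical subgroup: it is averaging over the nilpotent cone. All results hold at every infinitesimal character.

## 1. Introduction

### Setting

Let $G$ be a connected complex reductive group of rank $\ell$, with flag variety $X$ of dimension $n$. Let $\theta$ be an involution, $K=G^\theta$, and $z=\dim\mathfrak z(\mathfrak g)^{-\theta}$. As in [CGY], let $\mathcal C$ be one of the DG categories $\mathfrak g\text{-mod}_\chi$ or $\mathrm{D\text{-}mod}_\lambda(X)$. Here $\chi$ and $\lambda$ are arbitrary.

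A parabolic $P$ is *$\theta$-split* if $\bar P=\theta(P)$ is opposite to it. Up to conjugacy, these are the parabolics of the real form attached to $\theta$. Write
$$L=P\cap\bar P,\quad P=LN,\quad \bar P=L\bar N,\quad K_P=K\cap L,\quad \mathcal C_P=\mathcal C^{K_PN}.$$
In particular $\mathcal C_G=\mathcal C^K$. Let $\mathrm{Av}_!$ and $\mathrm{Av}_*$ denote the left and right adjoints to forgetting equivariance. We omit forgetful functors. The induction, Jacquet and Casselman–Jacquet functors are
$$i_P=\mathrm{Av}_*^{K/K_P}:\mathcal C_P\to\mathcal C_G,\qquad r_P=\mathrm{Av}_!^N:\mathcal C_G\to\mathcal C_P,$$
$$J_P=\mathrm{Av}_!^{\bar N}\mathrm{Av}_*^N:\mathcal C_G\to\mathcal C_{\bar P}.$$
We will see that these $!$-averages exist. Tautologically, $r_P$ is left adjoint to $i_P$.

Fix a minimal $\theta$-split parabolic, and call the $\theta$-split parabolics containing it *standard*. For standard $Q\subset P$, the functors $\mathrm{Av}_*^{K_P/K_Q}:\mathcal C_Q\to\mathcal C_P$ form a diagram of categories. Units of adjunction then give a cubical diagram $P\mapsto i_Pr_P$. Put
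$$\mathrm{DL}=\mathrm{fib}\Big(\mathrm{Id}\to\lim_{P\ne G}i_Pr_P\Big)=\Big[\mathrm{Id}\to\bigoplus_{P\text{ maximal}}i_Pr_P\to\cdots\to i_{P_{\min}}r_{P_{\min}}\Big],$$
with $\mathrm{Id}$ in degree $0$.

Throughout, $\mathrm{Hom}$ denotes the Hom complex. The *Serre functor* $\mathrm{Se}$ is the continuous functor with $\mathrm{Hom}(F,\mathrm{Se}\,E)=\mathrm{Hom}(E,F)^*$ for compact $E$.

### What was known

For $p$-adic groups, Bernstein's second adjointness theorem identifies the right adjoint of parabolic induction. The inverse Serre functor is the Deligne–Lusztig complex [BBK], which explains the Schneider–Stuhler duality theorem [SS].

For real groups and **minimal** $P$, the following was known.

* Chen and Yom Din [CY], building on [ENV], expressed $J_P$ by averaging functors and showed that it has both adjoints.
* Chen, Gaitsgory and Yom Din [CGY] proved parts (1) and (2) of Theorem A below. They conjectured part (3), in several equivalent forms [CGY, §4.4], and noted that they could write down neither the unit nor the counit.
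* Gaitsgory and Yom Din [GY] showed that this conjecture is equivalent to a compatibility of $J_P$ with derived contragredient duality. On abelian categories, that compatibility is due to Casselman, Miličić and Hecht–Schmid [HS].

Gaitsgory and Yom Din also proved that $\mathrm{Se}$ is an equivalence of $\mathcal C_G$, inverse to Drinfeld's pseudo-identity functor $\mathrm{Ps\text{-}Id}$. They asked for an expression of $\mathrm{Ps\text{-}Id}$ as a Deligne–Lusztig complex, observing that this requires a theory for all parabolics [GY, §0.2].

There are two related results. For category $\mathcal O$, the Serre functor was computed in [BBM]. A different second adjointness, for tempered representations, is proved in [Y].

### Results

**Theorem A (second adjointness).** *Let $P$ be any $\theta$-split parabolic.*

1. *The functor $\Upsilon=\mathrm{Av}_*^N:\mathcal C_{\bar P}\to\mathcal C_P$ is an equivalence, with inverse $\mathrm{Av}_!^{\bar N}$.*
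2. *We have $J_P\cong\mathrm{Av}_*^{\bar N}\mathrm{Av}_!^N$. This functor sends finitely generated objects of the heart into the heart.*
3. *The right adjoint of $i_{\bar P}$ is $J_P\otimes\det(\mathfrak k/\mathfrak k_P)[\dim N]$.*

By (1) and the arguments of [CGY, §§2.1–2.3], $J_P$ on $\mathfrak g$-modules is the derived functor of $\bar{\mathfrak n}$-nilpotent vectors in the $\mathfrak n$-adic completion.

**Theorem B (Deligne–Lusztig duality).** *On $\mathcal C_G$,*
$$\mathrm{Ps\text{-}Id}\cong\mathrm{Se}^{-1}\cong\mathrm{DL}[\ell-z].$$
*In particular, $\mathrm{DL}$ is an equivalence.*

By [GY], it follows that the composition of cohomological and contragredient duality on $\mathfrak g\text{-mod}_\chi^K$ is $\mathrm{DL}$, up to a twist by a graded line. We also obtain a real Schneider–Stuhler theorem. In it, Ext is taken in the derived category of *all* $(\mathfrak g,K)$-modules.

**Corollary.** *Let $F$ be a Harish-Chandra module with an infinitesimal character. Let $E$ be any finitely generated $(\mathfrak g,K)$-module, not necessarily admissible. Then*
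$$\mathrm{Ext}^j_{(\mathfrak g,K)}(E,F)^*\cong\mathrm{Ext}^{z-j}_{(\mathfrak g,K)}(\mathrm{DL}(F),E).$$

The last theorem goes beyond symmetric pairs. It seems to be new even for $H=K$.

**Theorem C (a formula for the Serre functor).** *Let $H\subset G$ be a reductive spherical subgroup. Let $\mathcal N$ be the cone of nilpotent elements of $\mathfrak h^\perp\subset\mathfrak g$, for an invariant form as in §2. The Serre functor of $\mathcal C^H$ is*
$$\mathrm{Se}(E)\cong\big(\exp_*\mathbb C_{\mathcal N}\star E\big)\otimes(\det\mathfrak h)^{-1}[2n-\dim H].$$
*Here $\mathbb C_{\mathcal N}$ is the constant sheaf, and $\star$ is the convolution action of $\mathrm{D\text{-}mod}(G)$.*

The papers [CGY, GY] allow any algebraically closed field of characteristic $0$. Our isomorphisms are constructed using the classical topology, and we assert them only over $\mathbb C$, the case relevant to real groups.

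### Method

Under the Matsuki correspondence, $i_P$ becomes integration over the *compact* manifold $G_{\mathbb R}/P_{\mathbb R}$. Second adjointness is then Poincaré duality combined with hyperbolic localization (§§3–4).

For Theorems B and C, we show that the kernel of $\mathrm{DL}$ is the dualizing complex of a real nilpotent cone. On that cone, its Fourier transform agrees with the skyscraper at $0$ (§5). This is a real, sheaf-theoretic counterpart of Springer's theorem on the Steinberg function of a finite Lie algebra [Sp]. Since matrix coefficient sheaves have nilpotent singular support, Serre duality follows (§6). In §7 we return to modules.

## 2. Conventions and quoted results

Fix a $\theta$-stable compact form $U\subset G$, with conjugation $\vartheta$. Put $G_{\mathbb R}=G^{\theta\vartheta}$ and $K_{\mathbb R}=K\cap U$. Fix a $G$- and $\theta$-invariant symmetric form on $\mathfrak g$ that is negative definite on $\mathfrak u$, and let $\langle\,,\rangle$ be its real part. For Theorem C there is no $\theta$, and we choose $U$ so that $H$ is $\vartheta$-stable.

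All sheaf categories are $\infty$-categories, and all functors are derived. For a real vector space $V$, let $\mathfrak l(V)$ be its orientation line shifted by $[\dim V]$. Thus $\omega_V=\mathbb C_V\otimes\mathfrak l(V)$ and $\Gamma_c(V,\mathbb C)=\mathfrak l(V)^{-1}$. Sheaves on closed subsets are extended by zero.

The twisting $\lambda$ defines a $G$-equivariant gerbe on $X$ for the discrete group $\mathbb C^\times$. For a semialgebraic subgroup $H\subset G$, let $\mathsf D^H$ be the category of bounded, semialgebraically constructible, $H$-equivariant twisted complexes on $X$. Such gerbes are locally trivial and homotopy invariant, so we suppress the twisting.

We use the following standard facts [BL].

* If $H/H'$ is contractible, then $\mathsf D^H\to\mathsf D^{H'}$ is fully faithful. For a contractible group, equivariance means local constancy along orbits.
* If $H=H_1H_2$, then $\mathrm{Av}^{H/H_2}$ restricted to $H_1$ is $\mathrm{Av}^{H_1/(H_1\cap H_2)}$, for both kinds of averaging.
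* If $H/H'$ is compact, then $\mathrm{Av}_*^{H/H'}$ is a proper direct image. Its right adjoint is $F\mapsto F\otimes\mathfrak l(\mathfrak h/\mathfrak h')$.

We also use three published results.

**(M) Matsuki correspondence** ([MUV]; see [SV, (2.7)] for the twisted form). The adjoint functors
$$\mathrm{Av}_!^{G_{\mathbb R}/K_{\mathbb R}}:\mathsf D^K\rightleftarrows\mathsf D^{G_{\mathbb R}}:\mathrm{Av}_*^{K/K_{\mathbb R}}$$
are inverse equivalences.

**(S) Specialization** [KS, §3.7, Theorem 4.2.3, Corollary 5.4.10]. Put $I=[0,\infty)$. Call a complex on $W\times I$ *$*$-extended* if it is the direct image of its restriction to $t>0$. Equivalently, its $!$-restriction to $t=0$ vanishes.

For a bounded complex $m$ on a real vector space $V$, let $\tilde m$ be the $*$-extension of its pullback under $(v,t)\mapsto tv$, $t>0$. Then $\nu m=\tilde m|_{t=0}$ is conic. Moreover:

* $\tilde m|_{0\times I}$ is constant.
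* $\Gamma_c(V,\nu m)\cong i_0^!m$.
* The Fourier–Sato transform $(\nu m)^\wedge$ is supported in $SS(m)\cap T_0^*V$.

The Fourier–Sato transform is an equivalence on conic complexes.

**(N) Norm map** [Kl]. For a compact Lie group $C$ and a $C$-equivariant complex $Q$ on a point, there is a natural map $(Q\otimes\mathfrak l(\mathfrak c))_{hC}\to Q^{hC}$. It is an isomorphism if $Q$ is coinduced from the trivial group.

## 3. Hyperbolic localization

Call a complex *invariant* under a flow if its cohomology sheaves are locally constant along flow lines. The next lemma is a real form of results of Goresky–MacPherson [GM] and Braden [Br]. We include a proof in the generality we need.

**Lemma 3.1.** *Let $\mathbb R$ act linearly and diagonalizably on $V_+$ with positive exponents, on $V_-$ with negative exponents, and trivially on a manifold with boundary $Y$. Let $\pi:V_+\times V_-\times Y\to Y$ be the projection. For a bounded invariant complex $F$, the natural composite*
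$$\pi_*\Gamma_{V_-\times Y}F\to\pi_*\Gamma_Y(F|_{V_+\times Y})\to\pi_!(F|_{V_+\times Y})$$
*is an isomorphism.*

The cases $V_+=0$ and $V_-=0$ are the *contraction principle*.

*Proof.* Omit the factor $Y$, and write $F_Z=F\otimes\mathbb C_Z$. Choose Euclidean norms making the eigenspaces orthogonal. Let $B$ be the open unit ball of $V_+$. The map factors as
$$\pi_*\Gamma_{V_-}F\to\pi_*F_{B\times V_-}\to\pi_*F_{B\times0}=\pi_!F_{B\times0}\to\pi_!F_{V_+}.$$
On a product with an interval made of flow segments, $F$ is pulled back from the other factor [KS, Proposition 2.7.8]. We apply this to each of the three arrows.

The flow identifies $(V_+\setminus0)\times V_-$ with $\partial B\times V_-\times\mathbb R$. The part lying in $B\times V_-$ becomes $\{t<0\}$. Since $\Gamma(\mathbb R,\mathbb C_{t<0})=0$, the first arrow is an isomorphism.

Let $D_R$ be the closed ball of radius $R$ in $V_-$. Reparametrizing flow segments gives $B\times(D_R\setminus0)\cong B\times\partial D_R\times[0,1)$. Since $\Gamma_c([0,1),\mathbb C)=0$, the map $\pi_*F_{B\times D_R}\to\pi_*F_{B\times0}$ is an isomorphism. The second arrow is the limit of these maps as $R\to\infty$.

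The third arrow is an isomorphism because $V_+\setminus B\cong\partial B\times[0,\infty)$. ∎

For $y\in i\mathfrak u$, let $P_y=L_yN_y$ be the parabolic defined by the nonnegative eigenvalues of $\mathrm{ad}\,y$. After conjugating by $K$, any $\theta$-split parabolic is $P=P_y$ with $y\in\mathfrak g_{\mathbb R}\cap i\mathfrak u$. We may assume that $\exp(sy)=\gamma(e^s)$ for a cocharacter $\gamma$ with $\theta\gamma=\gamma^{-1}$. Fix such data, and use the flow $\exp(sy)$ on $X$.

The fixed locus $X^0$ is a disjoint union of flag varieties of $L$. Let $X^+$ be the disjoint union of the $P$-orbits on $X$, and $X^-$ that of the $\bar P$-orbits. There are maps $p_\pm:X^\pm\to X$ and $q_\pm:X^\pm\to X^0$. The fibres of $q_+$ are the $N$-orbits, and those of $q_-$ are the $\bar N$-orbits. Put
$$h_!=q_{+!}\,p_+^*,\qquad h_*=q_{-*}\,p_-^!.$$
By base change, $h_!$ commutes with $!$-averaging over subgroups of $L$, and $h_*$ commutes with $*$-averaging over them.

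**Lemma 3.2.** *For an invariant complex $F$ there is a natural isomorphism $h_*F\cong h_!F$, compatible with equivariance under subgroups of $L$. Moreover,*
$$\mathrm{Av}_!^NF=0\iff h_!F=0\iff\mathrm{Av}_*^{\bar N}F=0.$$

*Proof.* The composite in Lemma 3.1 makes sense globally and defines a map $h_*F\to h_!F$. Each point of $X^0$ is fixed by a maximal torus of $L$. The big cell centred at that point is a flow-stable chart on which the flow is linear. Lemma 3.1 in these charts shows that the map is an isomorphism.

The second assertion follows from $p_+^*\mathrm{Av}_!^NF=q_+^!h_!F$ and $p_-^!\mathrm{Av}_*^{\bar N}F=q_-^*h_*F$. ∎

The orbits of $N$ and of $\bar N$ are flow-stable, so complexes equivariant for either group are invariant. Apply Lemma 3.2 to the cones of $F\to\mathrm{Av}_!^NF$ and $\mathrm{Av}_*^{\bar N}F\to F$. For every invariant $F$, we get
$$\mathrm{Av}_*^{\bar N}F\xrightarrow{\sim}\mathrm{Av}_*^{\bar N}\mathrm{Av}_!^NF,\qquad\mathrm{Av}_!^N\mathrm{Av}_*^{\bar N}F\xrightarrow{\sim}\mathrm{Av}_!^NF.\tag{3.1}$$
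The same holds with $N$ and $\bar N$ exchanged. This proves Theorem A(1) for constructible complexes.

## 4. Second adjointness for constructible complexes

Put $M_P=K_{\mathbb R}\cap L$ and $L_{\mathbb R}=G_{\mathbb R}\cap L$. The categories
$$\mathsf K_P=\mathsf D^{K_PN},\qquad\mathsf R_P=\mathsf D^{L_{\mathbb R}N}$$
are full subcategories of $\mathsf D^{M_P}$. In both, $N$ is the complex unipotent radical.

For $Q\subset P$, the Iwasawa decomposition gives $L_{\mathbb R}=M_P(L_{\mathbb R}\cap Q)$. Hence $\mathrm{Av}_*^{M_P/M_Q}$ maps $\mathsf R_Q$ to $\mathsf R_P$. These functors make $P\mapsto\mathsf R_P$ a diagram of categories.

**Proposition 4.1.** *The functors $\mathbb M_P=\mathrm{Av}_*^{K_P/M_P}:\mathsf R_P\to\mathsf K_P$ form an equivalence of diagrams.*

*Proof.* They form a map of diagrams by functoriality of direct image, applied to the maps of stacks $M_P\backslash X\to K_P\backslash X$. The left adjoint of $\mathbb M_P$ is $\mathbb M'_P=\mathrm{Av}_!^{L_{\mathbb R}/M_P}$. We use the same symbols for these averages on $X^0$. There they are inverse equivalences between $L_{\mathbb R}$- and $K_P$-equivariant complexes, by (M) for $L$.

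Let $F\in\mathsf K_P$, and let $C$ be the cone of $F\to\mathbb M'_PF$ in $\mathsf D^{M_P}$. The cone of the unit $F\to\mathbb M_P\mathbb M'_PF$ is $\mathbb M_PC$. Now $h_!C$ is the cone of $h_!F\to\mathbb M'_Ph_!F$, so $\mathbb M_Ph_!C=0$ by (M). Lemma 3.2 gives
$$h_!\mathbb M_PC\cong h_*\mathbb M_PC\cong\mathbb M_Ph_*C\cong\mathbb M_Ph_!C=0.$$
Since $\mathbb M_PC$ is $N$-equivariant, it vanishes by Lemma 3.2.

Similarly, let $F\in\mathsf R_P$, and let $C$ be the cone of $\mathbb M_PF\to F$. By (M), $\mathbb M'_Ph_*C=0$. Hence $h_!\mathbb M'_PC\cong\mathbb M'_Ph_!C=0$. So $\mathbb M'_PC=0$, and the counit is an isomorphism. ∎

**Proposition 4.2.** *The right adjoint of $i_{\bar P}:\mathsf K_{\bar P}\to\mathsf K_G$ is $\mathrm{Av}_*^{\bar N}r_P\otimes\mathfrak l$, where*
$$\mathfrak l=\mathfrak l(\mathfrak k_{\mathbb R}/\mathfrak m_P)\cong\det(\mathfrak k/\mathfrak k_P)[\dim N].$$

*Proof.* Let $A\in\mathsf R_{\bar P}$ and $F\in\mathsf R_G$. The flow lies in $G_{\mathbb R}$, so $F$ is invariant. Proposition 4.1, compactness of $K_{\mathbb R}/M_P$, and (3.1) give
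$$\begin{aligned}
\mathrm{Hom}(i_{\bar P}\mathbb M_{\bar P}A,\mathbb M_GF)
&\cong\mathrm{Hom}_{K_{\mathbb R}}(\mathrm{Av}_*^{K_{\mathbb R}/M_P}A,F)\\
&\cong\mathrm{Hom}_{M_P}(A,F\otimes\mathfrak l)\\
&\cong\mathrm{Hom}_{M_P}(A,\mathrm{Av}_*^{\bar N}F\otimes\mathfrak l)\\
&\cong\mathrm{Hom}_{\mathsf R_{\bar P}}(A,\mathrm{Av}_*^{\bar N}\mathrm{Av}_!^NF\otimes\mathfrak l).
\end{aligned}$$
Now apply the equivalence $\mathbb M_{\bar P}$. We have $\mathbb M_{\bar P}\mathrm{Av}_*^{\bar N}\cong\mathrm{Av}_*^{\bar N}\mathbb M_P$, since $K_P$ normalizes $\bar N$. We also have $\mathbb M_P\mathrm{Av}_!^N\cong r_P\mathbb M_G$, by passing to left adjoints in Proposition 4.1. ∎

It remains to identify this adjoint with $J_P$. We use nearby cycles and transversality, as [ENV, CY] do for minimal $P$.

**Proposition 4.3.** *On $\mathsf K_G$, the functors $\mathrm{Av}_*^{\bar N}\mathrm{Av}_!^N$ and $\mathrm{Av}_!^{\bar N}\mathrm{Av}_*^N$ are isomorphic and perverse t-exact.*

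*Proof.* Let $F^\sharp$ be the $*$-extension to $X\times I$ of the pullback of $F$ under $(x,t)\mapsto\gamma(t)^{-1}x$. Put $\Psi F=F^\sharp|_{t=0}$. For complex constructible $F$, this is the usual nearby cycles functor, computed along a ray. So $\Psi$ is t-exact and commutes with Verdier duality. If $F$ is invariant, then $F^\sharp$ is constant in $t$ and $\Psi F=F$.

Let $F\in\mathsf K_G$. For $e\in\bar{\mathfrak n}$, put
$$\kappa(e,t)=\exp\big(e+\mathrm{Ad}\,\gamma(t^2)\,\theta e\big).$$
For $t>0$, this lies in $\gamma(t)K\gamma(t)^{-1}$. It extends smoothly to $t=0$, with $\kappa(e,0)=\exp e$. The map
$$a:\bar{\mathfrak n}\times X\times I\to X\times I,\qquad(e,x,t)\mapsto(\kappa(e,t)x,t)$$
is a submersion over $I$. So $K$-equivariance and smooth base change give $a^*F^\sharp\cong\mathrm{pr}^*F^\sharp$. At $t=0$, this shows that $\Psi F$ is $\bar N$-equivariant.

Since $\bar{\mathfrak n}+\mathfrak p=\mathfrak g$, the restriction of $a$ to $\bar{\mathfrak n}\times X^+\times I$ is still a submersion over $I$ near $0\times X^+\times0$. The same isomorphism therefore shows that $p_+^*F^\sharp$ is $*$-extended.

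The complex $p_+^*F^\sharp$ is invariant under $s\cdot(x,t)=(\gamma(s)x,st)$. This action contracts $X^+\times I$ to $X^0\times0$. Apply the contraction principle on $X^0\times I$ and on $X^+\times I$. It identifies the $!$-restriction of $h_!F^\sharp$ to $t=0$ with the $!$-restriction of $p_+^*F^\sharp$ to $X^0\times0$, which is zero. So $h_!F^\sharp$ is $*$-extended.

The map $h_!F^\sharp\to h_!(\mathrm{Av}_!^NF)^\sharp$ is an isomorphism for $t>0$. Both sides are $*$-extended, so it is also an isomorphism at $t=0$. Thus $h_!$ kills the cone of $\Psi F\to\mathrm{Av}_!^NF$. This cone is invariant, so Lemma 3.2 gives
$$\Psi F=\mathrm{Av}_*^{\bar N}\Psi F\cong\mathrm{Av}_*^{\bar N}\mathrm{Av}_!^NF.$$
Applying this to $\mathbb DF$ and dualizing gives $\Psi F\cong\mathrm{Av}_!^{\bar N}\mathrm{Av}_*^NF$. ∎

## 5. The dualizing complex of the null cone

In §§5–6, $H$ is an open subgroup of a $\vartheta$-stable real algebraic subgroup of $G$. The cases we need are $H=G_{\mathbb R}$ and complex reductive $H$. Write $H=H_c\exp\mathfrak s$, with $H_c=H\cap U$ and $\mathfrak s=\mathfrak h\cap i\mathfrak u$.

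Put $V=\mathfrak h^\perp$, so that $\mathfrak g=\mathfrak h\oplus V$. Identify $V^*$ with $V$ using $\langle\,,\rangle$. For $y\in\mathfrak s$, let $V_y^+,V_y^0,V_y^-,V_y^{\ge0},V_y^{\le0}$ be the indicated sums of eigenspaces of $y$. The *null cone* is
$$\mathcal N=\bigcup_{y\in\mathfrak s}V_y^+.$$
It is a finite union of $H_c$-saturations of linear subspaces, so it is closed and semialgebraic. It is $H$-stable because $H=H_c(H\cap P_y)$. It consists of nilpotent elements, and $-\mathcal N=\mathcal N$.

The following lemma replaces the vanishing of the Steinberg character at nontrivial unipotent elements.

**Lemma 5.1.** *Let $0\ne\xi\in\mathcal N$, and put $C_\xi=\{y\in\mathfrak s:\xi\in V_y^{\ge0}\}$. Then $\Gamma_c(C_\xi,\mathbb C)=0$.*

*Proof.* Use the norm $\|v\|^2=-\langle v,\vartheta v\rangle$. Then $H_c$ acts orthogonally, and $\mathfrak s$ acts by symmetric operators. Consider the sublevel set of the Kempf–Ness function,
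$$C=\{y\in\mathfrak s:\|e^{-y}\xi\|\le\|\xi\|\}.$$
The function $t\mapsto\|e^{-ty}\xi\|^2$ is convex. So the closed sets $t^{-1}C$ decrease as $t\to\infty$, and their intersection is $C_\xi$. Hence $\Gamma_c(C_\xi,\mathbb C)=\mathrm{colim}_t\,\Gamma_c(t^{-1}C,\mathbb C)$. It suffices to show that $\Gamma_c(C,\mathbb C)=0$.

Choose $y_0$ with $\xi\in V_{y_0}^+$. Choose an Iwasawa decomposition $H=N_0A_0H_c$ with $y_0\in\mathrm{Lie}\,A_0$ dominant. Under $\mathfrak s\cong H/H_c\cong N_0A_0$, the set $C$ becomes $\{b:\|b^{-1}\xi\|\le\|\xi\|\}$.

Right translation by $e^{ty_0}$ makes $N_0A_0$ a trivial $\mathbb R$-bundle. The group $N_0A_0$ preserves $V_{y_0}^+$. Therefore $\|e^{-ty_0}b^{-1}\xi\|$ has negative derivative in $t$ and decreases from $\infty$ to $0$. It follows that $C\cong\partial C\times[0,\infty)$, which has no compactly supported cohomology. ∎

### Systems

Choose a maximal abelian subspace $\mathfrak a\subset\mathfrak s$ and a closed Weyl chamber $\mathfrak a^+$ for $\mathfrak h$. Call $H$ *good* if $\mathfrak a^+$ meets each $H_c$-orbit in $\mathfrak s$ exactly once. Connected groups are good, and so is $G_{\mathbb R}$. Assume for now that $H$ is good.

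The weights of $\mathfrak a$ on $\mathfrak g$ cut $\mathfrak a^+$ into finitely many relatively open cones $\sigma$. Order them by $\sigma\le\tau$ if $\sigma\subset\bar\tau$. The least cone is $o=\mathfrak a\cap\mathfrak z(\mathfrak g)$. The groups $P_y$, $N_y$, $M_y=H_c\cap P_y=Z_{H_c}(y)$ and the spaces $V_y^{?}$ depend only on the cone containing $y$, so we index them by $\sigma$. For $H=G_{\mathbb R}$, the $P_\sigma$ are exactly the standard parabolics.

A *system* on an $H_c$-space is a family of $M_\sigma$-equivariant complexes $A_\sigma$, with coherently compatible $M_\tau$-equivariant maps $A_\sigma\to A_\tau$ for $\sigma\le\tau$. Define the $H_c$-equivariant complex
$$\mathrm{Tot}(A_\sigma)=\mathrm{fib}\Big(A_o\to\lim_{\sigma>o}\mathrm{Av}_*^{H_c/M_\sigma}A_\sigma\Big)[-\dim o].$$
The limit is finite, and each $H_c/M_\sigma$ is a compact manifold. So $\mathrm{Tot}$ commutes with equivariant direct and inverse images and with the Fourier–Sato transform. It also commutes with $E\otimes-$ and $\mathcal Hom(E,-)$ for $H_c$-equivariant $E$.

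Let $B_\sigma\subset H_c/M_\sigma$ be closed semialgebraic subsets, with $B_\tau$ mapping into $B_\sigma$ for $\sigma\le\tau$. They define a closed cone
$$C=\bigcup_\sigma\{\mathrm{Ad}(h)y:y\in\sigma,\ hM_\sigma\in B_\sigma\}\subset\mathfrak s,$$
and
$$\mathrm{fib}\Big(\Gamma(B_o,\mathbb C)\to\lim_{\sigma>o}\Gamma(B_\sigma,\mathbb C)\Big)[-\dim o]\cong\Gamma_c(C,\mathbb C).\tag{5.1}$$
Indeed, the part of $C$ over the open star of $\sigma$ in $\mathfrak a^+$ projects to $B_\sigma$, compatibly in $\sigma$. Contracting the star linearly to a point of $\sigma$ shows that this projection is a homotopy equivalence. So the fibre in (5.1) is the cohomology of $C$ with support in $o$. Since $C$ is the product of $o$ and a cone, (5.1) follows.

Taking $B_\sigma=H_c/M_\sigma$ shows that a constant system $A$ has $\mathrm{Tot}(A)\cong A\otimes\mathfrak l(\mathfrak s)^{-1}$, equivariantly.

Taking $B_\sigma=\{hM_\sigma:\xi\in hV_\sigma^{\ge0}\}$ shows that the stalk of $\mathrm{Tot}(\mathbb C_{V_\sigma^{\ge0}})$ at $\xi$ is $\Gamma_c(C_\xi,\mathbb C)$. By Lemma 5.1,
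$$\mathrm{Tot}(\mathbb C_{V_\sigma^{\ge0}})\to\mathrm{Tot}(\mathbb C_{\{0\}})\quad\text{is an isomorphism on stalks at points of }\mathcal N.\tag{5.2}$$
The same holds for $V_\sigma^{\le0}$, where $C_\xi$ is replaced by $-C_\xi$.

**Proposition 5.2.** *If $H$ is good, the natural maps $\omega_{V_\sigma^+}\to\omega_{\mathcal N}$ induce an isomorphism*
$$\mathrm{Tot}(\omega_{V_\sigma^+})\xrightarrow{\sim}\omega_{\mathcal N}\otimes\mathfrak l(\mathfrak s)^{-1}.$$

*Proof.* Let $A$ be the cone of this map. It is constructible, conic, and supported on $\mathcal N$. It is $H$-equivariant, because $H_c/M_\sigma=H/(H\cap P_\sigma)$ and $H\cap P_\sigma$ preserves $V_\sigma^+$. We show that the non-equivariant complex $\mathrm{Hom}(A,A)$ vanishes, which gives $A=0$.

Put $E=\mathbb DA$. For closed $Z\subset V$, we have $\mathrm{Hom}(A,\omega_Z)=\Gamma_Z(V,E)$. Since $E$ is conic and supported on $\mathcal N$, we have $\Gamma_{\mathcal N}(V,E)=E_0$. So we must show that $\mathrm{Tot}\,\Gamma_{V_\sigma^+}(V,E)\to\mathrm{Tot}\,E_0$ is an isomorphism. As a map of systems, it factors as
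$$\Gamma_{V_\sigma^+}(V,E)\to\Gamma_{\{0\}}(V_\sigma^{\le0},E)\to\Gamma_c(V_\sigma^{\le0},E)\to E_0,$$
where the middle terms use the $*$-restriction of $E$.

Apply Lemma 3.1 to the flow $e^{-ty}$, $y\in\sigma$, with $Y=V_\sigma^0$. Then take sections supported at $0\in Y$. For conic complexes on $Y$, this agrees with $\Gamma_c(Y,-)$. We conclude that the composite of the first two arrows is an isomorphism.

The last arrow becomes an isomorphism after $\mathrm{Tot}$. To see this, tensor the $V^{\le0}$ version of (5.2) with $E$ and apply $\Gamma_c$. ∎

**Proposition 5.3.** *Let $H$ be arbitrary. Let $m$ be a bounded $H$-equivariant complex on $V$ with $SS(m)\cap T_0^*V\subset\mathcal N$. There is a natural $H$-equivariant isomorphism*
$$\Gamma_c(V,\omega_{\mathcal N}\otimes m)\cong i_0^!m\otimes\mathfrak l(V).$$

*Proof.* We construct $H$-equivariant maps
$$\Gamma_c(V,\omega_{\mathcal N}\otimes m)\xleftarrow{\ \alpha\ }\Gamma_c(V,\omega_{\mathcal N}\otimes\nu m)\xrightarrow{\ \beta\ }\Gamma_c(V,\omega_V\otimes\nu m).$$
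The last term is $i_0^!m\otimes\mathfrak l(V)$ by (S). To check that $\alpha$ and $\beta$ are isomorphisms, we may replace $H$ by its identity component, which is good.

*The map $\alpha$.* For a conic complex $A$, put $\Phi(A)=\mathrm{pr}_{I!}(\mathrm{pr}_V^*A\otimes\tilde m)$. This complex on $I$ has stalk $\Gamma_c(V,A\otimes\nu m)$ at $0$. Rescaling $V$ shows that it is constant on $t>0$, with value $\Gamma_c(V,A\otimes m)$. Let $\alpha$ be the generization map for $A=\omega_{\mathcal N}$.

We must show that $\Phi(\omega_{\mathcal N})$ is constant on $I$. The functor $\Phi$ commutes with $\mathrm{Tot}$. By Proposition 5.2, it suffices to treat $\Phi(\mathbb C_{V_\sigma^+})$.

Write $h_*\cong h_!$ for the isomorphism of Lemma 3.1 for the flow $e^{sy}$, $y\in\sigma$, with $Y=V_\sigma^0$ or $Y=V_\sigma^0\times I$. The functor $h_*$ preserves $*$-extended complexes, so $h_!\tilde m$ is $*$-extended. Over $t>0$, it agrees with $\widetilde{h_!m}$, by rescaling $V_\sigma^+$. Therefore
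$$\Phi(\mathbb C_{V_\sigma^+})=(h_!\tilde m)|_{0\times I}\cong\widetilde{h_!m}\,|_{0\times I},$$
which is constant by (S).

*The map $\beta$.* This is induced by $\omega_{\mathcal N}\to\omega_V$. Let $Q$ be the cone of that map.

For linear subspaces $S\subset V$, we have $(\omega_S)^\wedge=\mathbb C_{S^\perp}$, and inclusions of subspaces go to restriction maps. Also $(V_\sigma^+)^\perp=V_\sigma^{\ge0}$. By Proposition 5.2, $Q^\wedge\otimes\mathfrak l(\mathfrak s)^{-1}$ is therefore the cone of the map (5.2). So $Q^\wedge$ has zero stalks on $\mathcal N$.

By (S) and Fourier inversion, $\nu m=R^\wedge$ for a conic complex $R$ supported on $-\mathcal N=\mathcal N$. The projection formula gives
$$\Gamma_c(V,Q\otimes R^\wedge)\cong\Gamma_c(V,Q^\wedge\otimes R)=0.$$
So $\beta$ is an isomorphism. ∎

## 6. Serre duality on the flag variety

Define $a:\mathcal N\times X\to X$ by $a(v,x)=\exp(v)x$. This map is $H$-equivariant and semialgebraic. Put
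$$\mathbf A:\mathsf D^H\to\mathsf D^H,\qquad\mathbf AF=a_!(\omega_{\mathcal N}\boxtimes F).$$
For $F\in\mathsf D^H$, the complexes $\mathrm{Av}_!^{N_\sigma}F$ form a system. Indeed, $N_\sigma\subset N_\tau$ for $\sigma\le\tau$, and the universal property of $F\to\mathrm{Av}_!^{N_\sigma}F$ determines the transition maps and their coherences.

**Proposition 6.1.** *If $H$ is good, then $\mathrm{Tot}(\mathrm{Av}_!^{N_\sigma}F)\cong\mathbf AF\otimes\mathfrak l(\mathfrak s)^{-1}$, naturally in $F\in\mathsf D^H$.*

*Proof.* The map $V_\sigma^+\times(H\cap N_\sigma)\to N_\sigma$, $(v,h)\mapsto\exp(v)h$, is a local diffeomorphism at $(0,1)$. It commutes with conjugation by $e^{ty}$, $y\in\sigma$, which contracts both sides. So it is a diffeomorphism.

The group $H\cap N_\sigma$ is contractible, and $F$ is equivariant for it. Hence the map $F\to a_!(\omega_{V_\sigma^+}\boxtimes F)$ induced by $\omega_{\{0\}}\to\omega_{V_\sigma^+}$ is the unit $F\to\mathrm{Av}_!^{N_\sigma}F$. These maps form a map of systems. By the universal property, the systems $a_!(\omega_{V_\sigma^+}\boxtimes F)$ and $\mathrm{Av}_!^{N_\sigma}F$ are isomorphic. Now apply Proposition 5.2. ∎

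Consider the hypothesis
$$\text{every nilpotent element of }V\text{ lies in }\mathcal N.\tag{$*$}$$
It holds in both cases we need.

* For $H=G_{\mathbb R}$, we have $V=i\mathfrak g_{\mathbb R}$. Then $(*)$ follows from the real Jacobson–Morozov theorem, since the neutral element of a real $\mathfrak{sl}_2$-triple is conjugate into $\mathfrak s$.
* For complex reductive spherical $H$, the algebra $\mathbb C[\mathfrak h^\perp]^H$ is finite over $\mathbb C[\mathfrak g]^G$ [Kn, §7]. So homogeneous $H$-invariants of positive degree vanish on nilpotent elements. Then $(*)$ follows from the Hilbert–Mumford criterion.

Call $E\in\mathsf D^H$ *finite* if it lies in the thick subcategory generated by objects $!$-averaged from the trivial group.

**Theorem 6.2.** *Assume $(*)$. For $E,F\in\mathsf D^H$ with $E$ finite, there is a natural isomorphism*
$$\mathrm{Hom}_H(E,F)^*\cong\mathrm{Hom}_H\big(\mathbf AF\otimes\mathfrak l(\mathfrak h_c)[-2n],\,E\big).$$

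*Proof.* Write $\underline{\mathrm{Hom}}(E,F)=\Gamma(X,\mathcal Hom(E,F))$, an $H$-equivariant complex on a point. Let $b:G\times X\to X\times X$ be $(g,x)\mapsto(x,gx)$. Define the matrix coefficient sheaf
$$m_G=\mathrm{pr}_{G*}\,b^*(F\boxtimes\mathbb DE).$$
The two twistings cancel, because the gerbe is $G$-equivariant. The complex $m_G$ is $H\times H$-equivariant, so it descends to $G/H$. Let $m$ be its pullback to $V$ under $\exp$. The map $V\to G/H$ is $H$-equivariant, and is a local diffeomorphism at $0$.

We establish three properties of $m$.

*Singular support.* The map $b$ is a submersion, and $X$ is compact. By [KS, Propositions 5.4.4 and 5.4.5], each covector in $SS(m_G)\cap T_1^*G$ is pulled back from some $T_x^*X$ under $g\mapsto gx$. Such a covector annihilates a Borel subalgebra, so it is nilpotent. By $(*)$, we get $SS(m)\cap T_0^*V\subset\mathcal N$.

*Integral over $\mathcal N$.* Base change and the projection formula give
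$$\Gamma_c(V,\omega_{\mathcal N}\otimes m)\cong\Gamma(X,\mathbf AF\otimes\mathbb DE).$$

*Costalk at $0$.* The holomorphic submersion $b$ has real relative dimension $\dim_{\mathbb R}G-2n$. Its restriction to $1\times X$ is the diagonal $\Delta$. So
$$i_0^!m\otimes\mathfrak l(V)\cong i_1^!m_G[\dim_{\mathbb R}G]\cong\Gamma(X,\Delta^!(F\boxtimes\mathbb DE))[2n]=\underline{\mathrm{Hom}}(E,F)[2n].$$

Apply Proposition 5.3 and dualize. We obtain an $H$-equivariant isomorphism
$$\underline{\mathrm{Hom}}(\mathbf AF,E)\cong\underline{\mathrm{Hom}}(E,F)^*[-2n].\tag{6.1}$$

Put $Q=\underline{\mathrm{Hom}}(E,F)$, so that $\mathrm{Hom}_H(E,F)=Q^{hH_c}$. If $E$ is $!$-averaged from the trivial group, then $Q$ is coinduced. So the norm map (N) is an isomorphism for every finite $E$. Therefore
$$\mathrm{Hom}_H(E,F)^*\cong\big((Q\otimes\mathfrak l(\mathfrak h_c))_{hH_c}\big)^*\cong\big(Q^*\otimes\mathfrak l(\mathfrak h_c)^{-1}\big)^{hH_c}.$$
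Substituting (6.1) proves the theorem. ∎

## 7. Proofs of the main results

### From sheaves to D-modules

Let a complex algebraic subgroup $H\subset G$ have finitely many orbits on $X$. This holds for $K_PN$ and $K_P\bar N$, because $K_P$ has finitely many orbits on $X^0$.

Bounded coherent objects of $\mathrm{D\text{-}mod}_\lambda(X)^H$ are then regular holonomic. The Riemann–Hilbert correspondence identifies them with $\mathsf D^H$, compatibly with forgetting, averaging and convolution.

The objects $\mathrm{Av}_!^H\delta_x$ corepresent the $!$-fibre functors. These functors are continuous, and jointly conservative since there are finitely many orbits. So the $\mathrm{Av}_!^H\delta_x$ are compact generators. In particular, compact objects are finite objects of $\mathsf D^H$.

The domain of a partially defined left adjoint is closed under colimits. Hence the $!$-averages of §1 exist on the whole equivariant categories, and all functors in §1 are continuous. A natural transformation between continuous functors is determined by, and extends from, its restriction to $\mathsf D^H$, since $\mathsf D^H$ contains the compact objects. So isomorphisms and adjunctions established on the categories $\mathsf D^H$ extend.

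### From D-modules to $\mathfrak g$-modules

Choose a dominant $\lambda$ over $\chi$. We use these facts from [CGY, §1.2], valid also for singular $\chi$.

* The functor $\mathrm{Loc}:\mathfrak g\text{-mod}_\chi\to\mathrm{D\text{-}mod}_\lambda(X)$ is fully faithful. Its right adjoint $\Gamma$ is continuous and t-exact. In particular, $\mathrm{Loc}$ preserves compact objects.
* Both functors commute with the $G$-actions. So they pass to equivariant categories and commute with $*$-averaging and convolution.
* If a $!$-average exists on $\mathrm{Loc}\,F$, then it exists on $F$ and commutes with $\mathrm{Loc}$.

Thus the $\mathfrak g$-module categories are full subcategories of the D-module categories, preserved by all the averaging and convolution functors above.

### Proof of Theorem A

For D-modules, (1) follows from (3.1), (2) from Proposition 4.3, and (3) from Propositions 4.2 and 4.3. The isomorphisms and adjunctions restrict to $\mathfrak g$-modules along $\mathrm{Loc}$.

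For exactness, note that $\Gamma$ commutes with $\Upsilon$, hence with $J_P=\Upsilon^{-1}\mathrm{Av}_*^N$. A Harish-Chandra module $F$ equals $\Gamma(H^0\mathrm{Loc}\,F)$. So $J_PF=\Gamma J_P(H^0\mathrm{Loc}\,F)$ lies in the heart. ∎

### Proof of Theorem B

Take $H=G_{\mathbb R}$, so that $\dim o=z$. The functor $\mathrm{DL}$ is defined from the diagram $P\mapsto\mathsf K_P$ alone. By Propositions 4.1 and 6.1, the equivalence $\mathbb M_G$ identifies $\mathrm{DL}[-z]$ with
$$F\mapsto\mathrm{Tot}(\mathrm{Av}_!^{N_\sigma}F)\cong\mathbf AF\otimes\mathfrak l(\mathfrak s)^{-1}.$$
The connected reductive group $G$ acts trivially on $\det\mathfrak g$. Hence
$$\mathfrak l(\mathfrak s)\otimes\mathfrak l(\mathfrak k_{\mathbb R})=\mathfrak l(\mathfrak g_{\mathbb R})\cong\mathbb C[2n+\ell].$$
So $\mathrm{DL}[\ell-z]$ corresponds to $\mathbf A\otimes\mathfrak l(\mathfrak k_{\mathbb R})[-2n]$.

Since $K=K_{\mathbb R}\times\exp(i\mathfrak k_{\mathbb R})$ as a left $K_{\mathbb R}$-space, the restriction of $\mathrm{Av}_!^K\delta_x$ to $K_{\mathbb R}$ is $!$-averaged from the trivial group. Therefore $\mathbb M_G^{-1}=\mathrm{Av}_!^{G_{\mathbb R}/K_{\mathbb R}}$ sends compact objects to finite ones. For compact $E$ and $F$, Theorem 6.2 now gives
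$$\mathrm{Hom}(\mathrm{DL}(F)[\ell-z],E)\cong\mathrm{Hom}(E,F)^*=\mathrm{Hom}(F,\mathrm{Se}\,E).\tag{7.1}$$
This holds for D-modules, and hence for $\mathfrak g$-modules.

The functors $r_P$ and $i_P$ have continuous right adjoints, the latter by Theorem A. So they preserve compact objects, and so does $\mathrm{DL}$. Thus (7.1) extends by colimits to an adjunction between $\mathrm{DL}[\ell-z]$ and $\mathrm{Se}$. By [GY], $\mathrm{Se}$ is an equivalence with inverse $\mathrm{Ps\text{-}Id}$. The theorem follows. ∎

### Proof of the Corollary

The forgetful functor $\mathfrak g\text{-mod}_\chi^K\to\mathfrak g\text{-mod}^K$ has left adjoint $\iota^*=\mathbb C_\chi\otimes_{Z(\mathfrak g)}-$. Since $Z(\mathfrak g)$ is a polynomial ring in $\ell$ variables, its right adjoint is $\iota^!\cong\iota^*[-\ell]$.

The module $E$ has a finite resolution by finitely generated projective $(\mathfrak g,K)$-modules. So $E$ is compact, and hence so is $\iota^*E$. Theorem B gives
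$$\begin{aligned}
\mathrm{Hom}_{(\mathfrak g,K)}(E,F)^*&=\mathrm{Hom}(\iota^*E,F)^*\\
&\cong\mathrm{Hom}(\mathrm{DL}(F)[\ell-z],\iota^*E)\\
&\cong\mathrm{Hom}_{(\mathfrak g,K)}(\mathrm{DL}(F),E)[z].
\end{aligned}$$
Take cohomology in degree $-j$. ∎

### Proof of Theorem C

By $(*)$, the cone in the theorem is the null cone of §5. Use coordinates $(v,x')$ on $\mathcal N\times X$, with $x'=\exp(v)x$. In these coordinates, the right adjoint of $\mathbf A$ sends $E$ to the direct image of
$$\mathcal Hom(\mathrm{pr}_1^*\omega_{\mathcal N},\mathrm{pr}_2^!E)\cong\mathbb C_{\mathcal N}\boxtimes E$$
under $(v,x')\mapsto\exp(-v)x'$. Since $-\mathcal N=\mathcal N$, this direct image is
$$a_*(\mathbb C_{\mathcal N}\boxtimes E)=\exp_*\mathbb C_{\mathcal N}\star E.$$
It is $H$-equivariant because the kernel is equivariant under conjugation by $H$.

We have $\mathfrak l(\mathfrak h_c)\cong\det\mathfrak h[\dim H]$. So for compact $E$ and $F$, Theorem 6.2 gives
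$$\mathrm{Hom}(E,F)^*\cong\mathrm{Hom}\big(F,\ (\exp_*\mathbb C_{\mathcal N}\star E)\otimes(\det\mathfrak h)^{-1}[2n-\dim H]\big).$$
This holds for D-modules, and hence for $\mathfrak g$-modules. Since $\mathcal C^H$ is compactly generated, Yoneda's lemma identifies the right-hand object with $\mathrm{Se}(E)$, naturally in compact $E$. Both functors are continuous, so they agree on all of $\mathcal C^H$. ∎
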